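\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\title[Gowers uniformity beyond the square-root barrier]{Gowers uniformity of the primes in arithmetic progressions beyond the square-root barrier}
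\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k$ there is $\delta>0$ such that the primes up to $x$ are $U^k$-uniform, with a saving of any power of $\log x$, in every reduced residue class to almost all $x^\delta$-smooth moduli $q\le x^{1/2+\delta}$. It follows that, for smooth moduli, the Bombieri--Vinogradov theorem for nilsequences holds at a level greater than $1/2$, even when both the residue class and the nilsequence vary with the modulus. Shao and Ter\"av\"ainen obtained level $1/4$ with this uniformity, for all moduli. We deduce the Green--Tao--Ziegler asymptotic for linear equations in primes lying in arbitrarily prescribed classes to smooth moduli larger than $\sqrt x$.
\end{abstract}

\maketitle

\section{Introduction}

By the Bombieri--Vinogradov theorem, the estimate
\begin{equation}\label{BV}
\sum_{q\le x^\theta}\max_{(a,q)=1}\Big|\sum_{\substack{n\le x\\ n\equiv a\Mod q}}\Lambda(n)-\frac{x}{\varphi(q)}\Big|\ll_{A,\theta}\frac{x}{(\log x)^A}
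\end{equation}
holds for every $\theta<1/2$. Even the generalized Riemann hypothesis is not known to give more. This square-root barrier has been passed for special families of moduli, notably by Bombieri, Friedlander and Iwaniec \cite{BFI} for well-factorable weights and by Zhang \cite{Zhang} for smooth moduli.

To solve linear equations in the primes of a residue class one needs more than \eqref{BV}. One must control the Gowers norms of $\Lambda$ on the class, or its correlations with nilsequences. Shao and Ter\"av\"ainen \cite{ST} proved three versions of \eqref{BV} twisted by a nilsequence. Their level is $1/4$ if the class and the nilsequence may both depend on $q$. It is $1/3$ if the nilsequence is fixed, and $1/2$ if both are fixed and the absolute values are replaced by a well-factorable weight. They note that they could not pass the barrier even in this last setting.

We pass it for smooth moduli, in the most uniform of the three settings.

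\subsection{Gowers norms and nilsequences}

An integer is \emph{$y$-smooth} if it has no prime factor larger than $y$. Put
\[
\cS(x,\delta)=\{q\le x^{1/2+\delta}:\ q\text{ is $x^\delta$-smooth}\}.
\]
For fixed $\delta$, this set contains a positive proportion of the integers up to $x^{1/2+\delta}$. As in \cite{ST}, we compare $\Lambda$ with
\[
\Lambda_{q,w}(n)=\frac{qW}{\varphi(qW)}1_{(n,W)=1},\qquad W=\prod_{p\le w}p.
\]

\begin{definition}[Gowers norms]
Let $\cC$ denote complex conjugation. For $k\ge2$, the quantity $\|f\|_{U^k[N]}^{2^k}$ is the average of $\prod_{\omega\in\{0,1\}^k}\cC^{|\omega|}f(n+\omega\cdot h)$ over those $(n,h)\in\Z\times\Z^k$ for which every $n+\omega\cdot h$ lies in $[N]=\{1,\dots,N\}$. The norm on any finite arithmetic progression is defined by identifying it affinely with $[N]$. We write $U^k(x;q,a)$ for the norm on $\{1\le n\le x: n\equiv a\Mod q\}$.
\end{definition}

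\begin{theorem}\label{main}
For every $k\ge2$ there is $\delta_k>0$ with the following property. For every $A\ge1$ there is $B=B(k,A)$ such that, if $x\geq 3$ and $(\log x)^B\le w\le\exp(\sqrt{\log x})$, then
\[
\sum_{q\in\cS(x,\delta_k)}\frac1q\max_{(a,q)=1}\|\Lambda-\Lambda_{q,w}\|_{U^k(x;q,a)}\ll_{k,A}(\log x)^{-A}.
\]
The same holds with the M\"obius function $\mu$ in place of $\Lambda-\Lambda_{q,w}$.
\end{theorem}

Following \cite{ST}, let $\Psi_s(\Delta,K)$ be the class of nilsequences $F(g(n)\Gamma)$ in which $G/\Gamma$ is a filtered nilmanifold of degree at most $s$ and dimension at most $\Delta$ with a $K$-rational Mal'cev basis, $g$ is a polynomial sequence, and $\|F\|_{\mathrm{Lip}}\le1$.

\begin{theorem}\label{nil}
Let $s,\Delta,A\ge1$. There is $B=B(s,\Delta,A)$ such that, if $x\geq 3$ and $(\log x)^B\le w\le\exp(\sqrt{\log x})$, then
\[
\sum_{q\in\cS(x,\delta_{s+1})}\ \max_{(a,q)=1}\ \sup_{\psi\in\Psi_s(\Delta,\log x)}\Big|\sum_{\substack{n\le x\\ n\equiv a\Mod q}}(\Lambda-\Lambda_{q,w})(n)\psi(n)\Big|\ll_{s,\Delta,A}\frac{x}{(\log x)^A}.
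\]
The same holds with $\mu$ in place of $\Lambda-\Lambda_{q,w}$.
\end{theorem}

The level here depends on the degree $s$, but not on the dimension $\Delta$.

\begin{remark}
Smoothness of the moduli is essential to the proof, and we do not obtain level $1/2$ for all moduli. The numbers $\delta_k$ are computable, but they are extremely small and tend to $0$ as $k\to\infty$. The implied constants are ineffective, because we use the Siegel--Walfisz theorem.
\end{remark}

\subsection{Polynomial phases and earlier work}

Taking $G/\Gamma=\R/\Z$ gives the following.

\begin{corollary}\label{poly}
Let $s,A\ge1$, and let $w$ be as in Theorem \ref{nil}. Then
\[
\sum_{q\in\cS(x,\delta_{s+1})}\ \max_{(a,q)=1}\ \sup_{\substack{g\in\R[X]\\ \deg g\le s}}\Big|\sum_{\substack{n\le x\\ n\equiv a\Mod q}}(\Lambda-\Lambda_{q,w})(n)e(g(n))\Big|\ll_{s,A}\frac{x}{(\log x)^A}.
\]
\end{corollary}

We know of no earlier estimate of this kind at a level above $1/2$, even for one general linear phase $e(\alpha n)$ and one residue class. Apart from \cite{ST}, the closest results are these.
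\begin{itemize}
\item Matom\"aki \cite{Mat} reached level $1/2$ for a fixed linear phase, a fixed class and well-factorable weights.
\item Shao \cite{Shao} proved Gowers uniformity of $\mu$ in all classes to almost all $q\le x^{1/2-\varepsilon}$. His argument uses the small prime factors of typical integers and does not apply to $\Lambda$.
\item In the untwisted estimates of Zhang \cite{Zhang} and Polymath \cite{Pol}, the classes for different moduli must be compatible. Maynard \cite{May} allowed arbitrary classes, with a weak error term or for a minorant of the primes. These works have far better exponents than ours.
\item For $q=1$, arbitrary logarithmic savings are due to Leng \cite{Leng}, using the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. In all short intervals, uniformity of the primes is known for length $x^{3/5+\varepsilon}$ \cite{MPPTW}, and with strong quantitative bounds for length $x^{5/8+\varepsilon}$ \cite{Ter}. Our progressions may have fewer than $x^{1/2}$ terms.
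\end{itemize}

\subsection{The method}

The type II estimates of \cite{ST} use equidistribution of nilsequences on the intersection of two progressions. Beyond level $1/2$ that intersection typically has at most one point. We instead remove the twist by the Cauchy--Schwarz inequality and find cancellation in the coefficients. There are three steps.

First, a function with large Gowers norm correlates with a \emph{local} function. This is a function $\psi$ for which $\psi(u_1+\dots+u_J)$ is built from functions of only a few of the $u_i$.

Second, for a smooth modulus, the solution $m$ of $mn\equiv a$ is a sum of functions of $n$ with short periods, up to a bounded multiple of the modulus. So if $\psi$ is local, then $\psi(mn)$ can be removed by differencing in $n$. This extends the $q$-analogue of van der Corput's method \cite{HB,GR}. It lets us insert or delete a prime factor of size $x^\kappa$ in any long unweighted variable of a convolution. We use this to move prime factors between variables until only one long variable remains.

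Third, a convolution with a long M\"obius variable can in the same way be factored so finely that it becomes an almost balanced type II sum. We show that the classes $a_q\overline n\Mod q$ occurring in such a sum form a pseudorandom sample of all residue classes. This reduces the problem to the Gowers uniformity of $\mu$ on an interval.

\subsection{Notation}

We write $\LL=\log x$, $e(u)=e^{2\pi iu}$ and $[X]=\Z\cap[1,X]$. The divisor function is $\tau$, and $p$ always denotes a prime. A sequence is \emph{divisor-bounded} if it is $\ll(\tau(n)\LL)^{O(1)}$. The symbol $\E$ denotes an average, and an \emph{average of functions} is a finite convex combination. We assume throughout that $x$ is large.

\section{Applications}

Theorem \ref{main} gives the asymptotic formula of Green, Tao and Ziegler \cite{GT,GTZ} for primes in prescribed classes.

\begin{theorem}[Linear equations in primes to large moduli]\label{linear}
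Let $t\ge3$ and $A\ge1$, and let $L_1,\dots,L_t:\Z^d\to\Z$ be pairwise linearly independent linear forms. There is a set $\mathcal B$ with $\sum_{q\in\mathcal B}1/q\ll\LL^{-A}$ such that the following holds for every $q\in\cS(x,\delta_{t-1})\setminus\mathcal B$. Let $b_1,\dots,b_t$ be any integers coprime to $q$, and let $\Omega\subset[-x/q,x/q]^d$ be a convex set on which $1\le qL_i+b_i\le x$ for all $i$. Then
\[
\sum_{\mathbf n\in\Omega\cap\Z^d}\prod_{i=1}^t\Lambda(qL_i(\mathbf n)+b_i)=\operatorname{vol}(\Omega)\prod_p\beta_p+O\big((x/q)^d\LL^{-A}\big),
\]
where
\[
\beta_p=\E_{\mathbf n\in(\Z/p\Z)^d}\prod_{i=1}^t\frac p{p-1}1_{p\nmid qL_i(\mathbf n)+b_i}.
\]
The implied constants depend only on $A$ and the forms.
\end{theorem}

For every $Q$, the set $\mathcal B$ has $O(Q\LL^{-A})$ elements up to $Q$. The corresponding theorem of \cite{ST} covers almost all $q\le x^{1/4-\varepsilon}$, with a qualitative error term. One special case is a form of Vinogradov's theorem.

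\begin{corollary}[Three primes]\label{three}
Let $x$ be a large odd integer. For all $q\in\cS(x,\delta_2)$ outside a set $\mathcal B$ as above, and all reduced classes $a_1,a_2,a_3$ with $a_1+a_2+a_3\equiv x\Mod q$, there are primes $p_i\equiv a_i\Mod q$ with $p_1+p_2+p_3=x$.
\end{corollary}

\section{Local functions and Gowers norms}

Let $h_1,\dots,h_r$ be independent random variables taking finitely many values. The \emph{box norm} of a function $F(h_1,\dots,h_r)$ is given by
\[
\|F\|_\Box^{2^r}=\E_{h^0,h^1}\prod_{\omega\in\{0,1\}^r}\cC^{|\omega|}F(h_1^{\omega_1},\dots,h_r^{\omega_r}),
\]
where $h^0,h^1$ are independent copies of $h$. A \emph{cylinder function} is an average of products $b_1\cdots b_r$, where $|b_i|\le1$ and $b_i$ does not depend on $h_i$. A product of cylinder functions is a cylinder function. For any cylinder function $b$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{box}
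|\E_hF(h)b(h)|\le\|F\|_\Box;
\end{equation}
see \cite[Appendix B]{GT}. Apply this in a cyclic group of order $\asymp N$, absorbing the ranges of the variables into $b$. If $r\ge2$, $m\in\Z$ and $f$ is supported on $[N]$, we obtain
\begin{equation}\label{boxU}
\sum_{|h_1|,\dots,|h_r|\le CN}f(m+h_1+\dots+h_r)b(h)\ll_{r,C}N^r\|f\|_{U^r[N]}.
\end{equation}

\begin{definition}[Local functions]
Let $1\le s\le J$. The class $\cA(s,J)$ consists of the functions $\psi:\Z\to\mathbb C$ for which $\psi(u_1+\dots+u_J)$, as a function on $\Z^J$, is an average of products of $1$-bounded functions, each depending on at most $s$ of the variables $u_i$. For finitely supported $f$, put
\[
\|f\|_{s,J}=\sup_{\psi\in\cA(s,J)}\Big|\sum_nf(n)\psi(n)\Big|.
\]
\end{definition}

This class contains the polynomial phases of degree at most $s$. It is closed under products, conjugation, averages, and substitutions $n\mapsto un+v$ with $u,v\in\Z$. It shrinks as $J$ increases. For a finite interval $I$ we have
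\begin{equation}\label{cutoff}
1_I(n)=\int_0^1\widehat{1_I}(\theta)e(\theta n)\,d\theta,\qquad\int_0^1|\widehat{1_I}(\theta)|\,d\theta\ll\log(2+|I|).
\end{equation}
In particular, $\|f1_I\|_{s,J}\ll\|f\|_{s,J}\log(2+|I|)$.

The next two proofs repeatedly replace a function by a dual function. This device comes from work of Peluse and Prendiville \cite{PP}, and is called stashing by Manners \cite{Man}.

\begin{lemma}\label{dual}
Let $1\le s<J$ and let $f$ be supported on $[N]$. The following hold, with constants depending on $s$ and $J$.
\begin{enumerate}
\item[(i)] $\|f\|_{s,J}\ll N\|f\|_{U^{s+1}[N]}$.
\item[(ii)] If $|f|\le1$, there is $\psi\in\cA(s,J)$, periodic modulo a prime exceeding $N$, such that $|\sum_nf(n)\psi(n)|\gg N\|f\|_{U^{s+1}[N]}^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply \eqref{boxU} to the identity
\[
\sum_nf(n)\psi(n)=N^{-s}\sum_{h_1,\dots,h_s\in[N]}\ \sum_{|h_{s+1}|\le sN}(f\psi)(h_1+\dots+h_{s+1}).
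\]

For (ii), work in $G=\Z/N'\Z$, where $N'\in[2^{s+1}N,2^{s+2}N]$ is prime. Then $\|f\|_{U^{s+1}(G)}\asymp\|f\|_{U^{s+1}[N]}$. Let $\cD_0$ be the set of $1$-bounded functions on $G$, and let $\cD_{l+1}$ consist of the dual functions
\begin{equation}\label{dualdef}
n\mapsto\E_{h\in G^{s+1}}\prod_{\omega\ne0}g_\omega(n+\omega\cdot h),\qquad g_\omega\in\cD_l.
\end{equation}

We first show that $\cD_l\subset\cA(s,s+l)$. This is trivial for $l=0$. For the inductive step, put $n=u_1+\dots+u_{s+l+1}$ in \eqref{dualdef} and replace each $h_i$ by $h_i-u_i$. For fixed $h$, the argument of every $g_\omega$ is now a constant plus a sum of at most $s+l$ of the $u_i$. So the inductive hypothesis applies to each factor.

It remains to show that there is $C_l$ with the following property: every $1$-bounded $g$ with $\|g\|_{U^{s+1}(G)}\ge\eta$ satisfies $|\E g\psi|\ge\eta^{C_l}$ for some $\psi\in\cD_l$. For $l=0$, use the dual function of $g$. Assume the property for $l$, and suppose that
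\[
\Big|\E_{n,h}\prod_\omega g_\omega(n+\omega\cdot h)\Big|\ge\eta'
\]
for some $1$-bounded $g_\omega$. For any one vertex $\omega$, this average equals $\E g_\omega g^*$, where $g^*$ is a $1$-bounded function built from the other entries. Hence $\E|g^*|^2\ge\eta'^2$. Now $\E|g^*|^2$ is the same average with $g_\omega$ replaced by $\overline{g^*}$, so the Gowers--Cauchy--Schwarz inequality gives $\|g^*\|_{U^{s+1}(G)}\ge\eta'^2$. By the inductive hypothesis, we can therefore replace $g_\omega$ by an element of $\cD_l$ and keep the average at least $\eta'^{2C_l}$ in modulus.

Start with $g_\omega=\cC^{|\omega|}g$ and do this for each $\omega\ne0$ in turn. The result is a correlation of $g$ with an element of $\cD_{l+1}$, as required.
\end{proof}

We shall also meet an average of Gowers norms over short progressions. Fix $k\ge2$. Given $1\le Q\le M$ and $f$ supported on $[M]$, put $H=\lfloor M/Q\rfloor$ and
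\begin{equation}\label{defU}
\begin{split}
\Box_f(q,m)&=\big\|f(m+q(h_1+\dots+h_k))\big\|_\Box^{2^k},\\
\cU(f)^{2^k}&=\frac1{QM}\sum_{Q\le q\le2Q}\ \sum_{m\in\Z}\Box_f(q,m),
\end{split}
\end{equation}
where the $h_i$ are uniform on $[H]$. Then $\cU$ is a seminorm, and $\cU(f)^{2^k}\ll M^{-1}\sum_m|f(m)|^{2^k}$.

The following is a concatenation lemma, of the kind introduced by Tao and Ziegler \cite{TZ} and made quantitative in \cite{PP,KKL}. We prove the form that we need.

\begin{lemma}\label{concat}
Let $\varepsilon>0$. There are $r\ge2$ and $C$, depending only on $k$ and $\varepsilon$, with the following property. Let $\eta=(\log M)^{-A}$, where $A\ge1$ and $M$ is large in terms of $k,\varepsilon,A$. If $H\ge M^\varepsilon$, $|f|\le1$ and $\cU(f)\ge\eta$, then $\|f\|_{U^r[M]}\ge\eta^C$.
\end{lemma}

\begin{proof}
A \emph{system of shape $(r,R,L)$} is a random $r\times R$ array $\mathbf q=(q_{ij})$, together with a length $L$. The entries of any one row must be independent and uniform on $\Z\cap[Q,2Q]$, but different rows may be dependent. Given $\mathbf q$, let $\sigma_i$ be the law of $\sum_jq_{ij}h_j$, with the $h_j$ independent and uniform on $[L]$. Put
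\[
\langle(g_\omega)\rangle=\E_{\mathbf q}\frac1M\sum_m\E_{u,u'}\prod_{\omega\in\{0,1\}^r}g_\omega(m+\omega\cdot(u-u')),
\]
where $u_i,u_i'$ are independent with law $\sigma_i$. Write $\langle f\rangle$ when $g_\omega=\cC^{|\omega|}f$. Call a system \emph{good} if $\eta^{O(1)}H\le L\le H$ and $\langle f\rangle\ge\eta^{O(1)}$. By hypothesis, the system of shape $(k,1,H)$ with equal rows is good.

We claim that a good system of shape $(r,R,L)$ yields a good system of shape $(r(2^r-1),2R,L')$. As in the previous proof, replace each $g_\omega$ with $\omega\ne0$ in turn by the conjugate of the dual function of the other entries. All functions remain $1$-bounded and supported on $|m|\ll M$, so each replacement at worst squares the lower bound, up to a constant. We arrive at $|\langle(g_\omega)\rangle|\ge\eta^{O(1)}$, where $g_0=f$. By the symmetry of the cube, the other entries have the form
\[
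g_\omega(m)=\E_{\mathbf q^\omega}\E_{v,v'}\prod_{\omega'\ne0}g_{\omega,\omega'}(m+\omega'\cdot(v-v')),\qquad |g_{\omega,\omega'}|\le1.
\]
Here the $\mathbf q^\omega$ are independent copies of $\mathbf q$, and $v,v'$ are drawn from $\mathbf q^\omega$.

For each $\omega\ne0$ choose $i(\omega)$ with $\omega_{i(\omega)}=1$. Let $L'=\lfloor\eta^{C'}L\rfloor$ with $C'$ large. For $j\in[r]$, draw $a_{\omega,j}$ from row $i(\omega)$ of $\mathbf q$ and $b_{\omega,j}$ from row $j$ of $\mathbf q^\omega$, using $L'$ in place of $L$. Make the substitutions
\[
m\mapsto m+\sum_{\omega,j}(a_{\omega,j}+b_{\omega,j}),\qquad u_i\mapsto u_i-\sum_{\omega:\,i(\omega)=i}\ \sum_ja_{\omega,j},
\]
and, inside $g_\omega$, substitute $v_j\mapsto v_j-b_{\omega,j}$. The total error is $O(L'/L)$. Afterwards, the factor $g_{\omega,\omega'}$ does not depend on the pair $(a_{\omega,j},b_{\omega,j})$ if $\omega'_j=1$.

Apply \eqref{box} with these pairs as the variables, and then H\"older's inequality. This gives $\langle f\rangle\ge\eta^{O(1)}$ for the system whose row $(\omega,j)$ is row $i(\omega)$ of $\mathbf q$ followed by row $j$ of $\mathbf q^\omega$. The claim follows.

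Iterate the claim until $R\ge2/\varepsilon$, so that $L^R\ge M$. For random $q\in[Q,2Q]$ and $h,h'\in[L]$, the law of $q(h-h')$ is an atom of mass $1/L$ at $0$ plus a measure $\pi$ on $0<|n|\le2QL$. We have $\pi(n)\ll\tau(|n|)/(QL)$. The value at $0$ of the $R$-fold convolution of this law is $\E_{\mathbf q}\|\sigma_i\|_2^2$, so
\[
\E_{\mathbf q}\|\sigma_i\|_2^2\le L^{-R}+2^R\|\pi\|_2^2\ll\frac1M+\frac{(\log M)^3}{QL}\le\frac{\eta^{-O(1)}}M.
\]
By Markov's inequality, we can fix $\mathbf q$ so that $\|\sigma_i\|_2^2\le\eta^{-O(1)}/M$ for every $i$, and
\[
\frac1M\sum_m\sum_{h\in\Z^r}\prod_{i=1}^r\mathbb P(u_i-u_i'=h_i)\prod_\omega\cC^{|\omega|}f(m+\omega\cdot h)\ge\eta^{O(1)}.
\]
Each probability is at most $\|\sigma_i\|_2^2$. Every factor except $f(m+h_1+\dots+h_r)$ omits some $h_i$. The lemma follows on applying \eqref{boxU} for each $m\in[M]$.
\end{proof}

We quote two results from higher order Fourier analysis. The first is due to Leng \cite[Section 5]{Leng}. The Siegel correction appearing there is removed by \cite[Theorem 2.5]{TT} and Siegel's theorem.

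\begin{theorem}\label{leng}
For all $r\ge2$, $A\geq1$ and $N\geq 2$, we have $\|\mu\|_{U^r[N]}\ll_{r,A}(\log N)^{-A}$.
\end{theorem}

The second is the converse of the inverse theorem \cite[Lemma B.5]{LSS}. It is needed only for Theorem \ref{nil}.

\begin{lemma}\label{converse}
Let $0<\eta<1/2$ and $K\ge2$. If $|f|\le1$ and $|\E_{n\in[N]}f(n)\psi(n)|\ge\eta$ for some $\psi\in\Psi_s(\Delta,K)$, then $\|f\|_{U^{s+1}[N]}\ge(\eta/K)^{O_{s,\Delta}(1)}$.
\end{lemma}

\section{Reduction to short divisor sums}

\subsection{The approximation statement}

Fix $k\ge2$ and put $s=k-1$. Let $\rho>0$ be sufficiently small in terms of $k$, and set
\begin{gather*}
j_0=\lceil100s/\rho^2\rceil,\qquad r_0=(s+1)\binom{j_0}{s},\qquad J=j_0(r_0+1),\\
\kappa=2^{-r_0-6}\rho^2,\qquad\delta=\delta_k=2^{-r_0}\kappa/100,\\
D=x^{4\rho},\qquad P=x^\kappa,\qquad y=x^\delta.
\end{gather*}
Implied constants may depend on $k$ and $A$, but exponents written $O(1)$ do not depend on $A$.

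For $x^{1/2}\le Q\le x^{1/2}y$, let $\cQ$ be the set of $y$-smooth $q\in[Q,2Q]$ whose squarefull part is at most $y$. Every prime power dividing such a $q$ is at most $y$. For finitely supported $f$, define the seminorms
\[
E(f;q)=\max_{(a,q)=1}\ \sup_{\psi\in\cA(s,J)}\Big|\sum_{n\equiv a\Mod q}f(n)\psi(n)\Big|,\qquad\cE(f)=\sum_{q\in\cQ}E(f;q).
\]
We call $f$ \emph{negligible} if $\cE(f)\ll_Ax\LL^{-A}$ for every $A$, uniformly in $Q$.

A \emph{short divisor sum} is a function
\[
n\mapsto\sum_{d\mid n,\ d\le D}\lambda_d(n),\qquad\text{where }|\lambda_d(u)|+u|\lambda_d'(u)|\ll(\tau(d)\LL)^{O(1)}\text{ for real }u>0.
\]

\begin{proposition}\label{approx}
Let $f$ be $\Lambda$ or $\mu$. There is a short divisor sum $f^{\mathrm I}$ such that $(f-f^{\mathrm I})1_{[x]}$ is negligible.
\end{proposition}

This is proved in Section \ref{combine}. We first show that it suffices.

\subsection{Deduction of Theorems \ref{main} and \ref{nil}}

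Write $\cS=\cS(x,\delta)$ and $g=(f-f^{\mathrm I})1_{[x]}$, so that $|g|\le x^{o(1)}$. Let $f_q=\Lambda_{q,w}$ if $f=\Lambda$, and $f_q=0$ if $f=\mu$.

\subsubsection*{Step 1: Extending the set of moduli}
We claim that, for every $A$,
\begin{equation}\label{allq}
\sum_{q\in\cS}E(g;q)\ll_Ax\LL^{-A}.
\end{equation}
The moduli with squarefull part exceeding $y$ contribute at most $x^{1+o(1)}y^{-1/2}$ by the trivial bound. So Proposition \ref{approx} handles all $q\ge x^{1/2}$.

For $q<x^{1/2}$, consider the integers $r\in[x^{1/2}/q,x^{1/2}y/q]$ with all prime factors in $[y^{1/2},y]$. Their reciprocals have sum $\gg1$: multiply such primes until the product first reaches $x^{1/2}/q$, and use Mertens' theorem at each of the $O(1)$ steps. Splitting a class modulo $q$ into classes modulo $qr$, and bounding the non-reduced ones trivially, gives
\[
E(g;q)\le rE(g;qr)+x^{1+o(1)}q^{-1}y^{-1/2}.
\]
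Divide by $r$ and sum over $r$ and $q$. Each product $qr$ lies in $\cS$ and occurs $O(1)$ times. This proves \eqref{allq}.

\subsubsection*{Step 2: Identifying the short divisor sum}
We claim that, for $q\in\cS$,
\begin{equation}\label{ident}
E\big((f^{\mathrm I}-f_q)1_{[x]};q\big)\ll\frac xq\LL^{-A}+\LL^{O_A(1)}E(g;q).
\end{equation}
Let $Y=\LL^B\le w$, with $B$ large in terms of $A$. Let $A_1$ be large in terms of $B$.

By the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}, we may replace $1_{(n,W)=1}$ by an upper bound sieve of level $D$. The $\ell^1$ error on each reduced class is $O_{A'}(x\LL^{-A'}/q)$ for every $A'$. This turns $f^{\mathrm I}-f_q$ into a short divisor sum.

Discard $n\le x\LL^{-A_1}$, and divide the rest of $[x]$ into intervals $I$ of length $\asymp x\LL^{-2A_1}$. On $I$, replace each $\lambda_d(n)$ by its value at an endpoint. The $\ell^1$ error on a reduced class within $I$ is $\ll\LL^{O(1)-A_1}|I|/q$. On integers coprime to $q$, the resulting function equals
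\begin{equation}\label{fourier}
\sum_{\substack{l\le D\\(l,q)=1}}c_l\sum_{\substack{b\Mod l\\(b,l)=1}}e(bn/l),\qquad c_l=\sum_{\substack{d\le D,\ l\mid d\\(d,q)=1}}\frac{\lambda_d}{d}\ll\frac{(\tau(l)\LL)^{O(1)}}l.
\end{equation}

\emph{Large denominators.} Consider the $U^k$ norm of the terms $l>Y$ on a reduced class within $I$. This progression has more than $x^{1/3}$ terms. Parametrizing it preserves the denominator of each frequency, since $(l,q)=1$.

Expand the $2^k$th power of the norm as a sum over tuples $(\theta_\omega)$ in $\mathbb Q/\Z$, with denominators $l_\omega$. By summing geometric series, the tuples which fail to satisfy
\begin{equation}\label{relations}
\sum_\omega\theta_\omega=0,\qquad\sum_\omega\omega_i\theta_\omega=0\quad(1\le i\le k)
\end{equation}
contribute $\ll D^{2^{k+1}}x^{-1/3+o(1)}$ in total. The other tuples contribute
\[
\ll\LL^{O(1)}Y^{-1/2}\sum_{\eqref{relations}}l_0^{1/2}\prod_\omega\frac{\tau(l_\omega)^{O(1)}}{l_\omega}.
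\]
Extended to all solutions of \eqref{relations}, this sum is an Euler product. In the factor at $p$, the largest denominator $p^a$ occurs at two vertices at least, and \eqref{relations} determines those two frequencies from the others. So the factor is $1+O(\sum_{a\ge1}(a+1)^{O(1)}p^{-3a/2})$, and the product converges. By Lemma \ref{dual}(i), the terms $l>Y$ make an acceptable contribution to \eqref{ident}.

\emph{Small denominators.} Let $l\le Y$ with $(l,q)=1$. Multiply \eqref{fourier} by $e(-n/l)$ and sum over $n\in I$, $n\equiv a\Mod q$. The result is $c_l|I|/q+O(D^3)$. Using \eqref{cutoff} to replace $f^{\mathrm I}$ by $f$, we obtain, for every reduced $a$,
\[
c_l\frac{|I|}q=\sum_{\substack{n\in I\\n\equiv a\Mod q}}(f-f_q)(n)e(-n/l)+O\Big(\LL E(g;q)+\LL^{O(1)-A_1}\frac{|I|}q\Big).
\]
The left side does not depend on $a$, so we average over $a$. The sum on the right becomes
\[
\frac1{\varphi(q)}\sum_{n\in I,\ (n,q)=1}(f-f_q)(n)e(-n/l),
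\]
and this is $O_{A'}(x\LL^{-A'}/q)$ for every $A'$.

Indeed, suppose that $f=\Lambda$. On the integers of $I$ which are coprime to $q$ and congruent to $b$ modulo $l$, both $\Lambda$ and $\Lambda_{q,w}$ have sum $1_{(b,l)=1}|I|/\varphi(l)+O(x\LL^{-A'})$. This follows from the Siegel--Walfisz theorem and from the fundamental lemma respectively, using $l\le w$. If $f=\mu$, write $\mu1_{(\cdot,q)=1}$ as the convolution of $\mu$ with the indicator of the integers $d\mid q^\infty$. Apply the Siegel--Walfisz theorem for $d\le x^{1/2}$ and Rankin's bound for $d>x^{1/2}$.

There are at most $Y^2$ frequencies with $l\le Y$. Bounding each trivially and summing over $I$ proves \eqref{ident}.

\subsubsection*{Step 3: Conclusion}
Put $E_q=E((f-f_q)1_{[x]};q)$. By \eqref{allq} and \eqref{ident}, we have $\sum_{q\in\cS}E_q\ll x\LL^{1-A}$.

Parametrize a reduced class as $b+q[N]$. Apply Lemma \ref{dual}(ii) to $n\mapsto(f-f_q)(b+qn)$, divided by a bound $O(\LL)$ for its modulus. The resulting $\psi$ has prime period $N'>N>y$, so $q$ has an inverse $\overline q$ modulo $N'$. The function $m\mapsto\psi(\overline q(m-b))$ lies in $\cA(s,J)$, and equals $\psi(n)$ at $m=b+qn$. Hence
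\[
\max_{(a,q)=1}\|f-f_q\|_{U^k(x;q,a)}\ll\LL\,(qE_q/x)^c
\]
for some $c=c(k)\in(0,1)$. Since $A$ is arbitrary, Theorem \ref{main} follows by H\"older's inequality.

The class $\Psi_s(\Delta,K)$ is closed under $n\mapsto b+qn$. By Lemma \ref{converse}, the inner sum in Theorem \ref{nil} is therefore
\[
\ll\frac xq\LL^2\|f-f_q\|_{U^{s+1}(x;q,a)}^{c'}
\]
for some $c'=c'(s,\Delta)\in(0,1)$. Another application of H\"older's inequality gives Theorem \ref{nil}.\qed

\section{Type I estimates}

Let $\cP$ be the set of primes in $[P,2P]$, and put
\[
\xi_p(n)=1_{p\mid n}-\frac1p.
\]
A \emph{fluctuation of length $N$} is a sequence
\[
\beta(n)=1_I(n)\sum_{p\in\cP}\gamma_p\xi_p(n),
\]
where $I\subset[N]$ is an interval and $|\gamma_p|\le1$. A nonzero integer of size $x^{O(1)}$ has $O(1)$ prime factors in $\cP$. In particular $\beta\ll1$ when $N\ll x$. No prime in $\cP$ divides a $y$-smooth number.

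The following estimate is what allows us to insert and delete prime factors.

\begin{proposition}\label{fluct}
Let $N\ge x^{\rho^2}$ and $MN\asymp x$. If $\alpha$ is divisor-bounded and supported on $[M]$, and $\beta$ is a fluctuation of length $N$, then $\alpha*\beta$ is negligible.
\end{proposition}

We prove it here for $N\ge x^{1/2+3\rho}$, and in Section \ref{typeII} for smaller $N$. The next lemma is used in both places.

\begin{lemma}\label{twist}
Let $T\ge x^{\rho^2/5}$, and let $\ell_1,\dots,\ell_{j_0}\le x^{\rho^2/(20s)}$ be $y$-smooth. For each $i$, let $m_i:\Z\to\Z$ and $b_i:\Z\to\mathbb C$ have period $\ell_i$, with $|b_i|\le1$, and put $m(t)=\sum_im_i(t)$. Let $L_1,L_2$ be integer polynomials of degree at most $1$, and let $\psi_1,\psi_2\in\cA(s,J)$. Then, for any integers $c_p$ and any $|\gamma_p|\le1$,
\[
\sum_{t\in[T]}\Big(\sum_{p\in\cP}\gamma_p\xi_p(t-c_p)\Big)\psi_1\big(L_1(t)m(t)\big)\psi_2\big(L_2(t)m(t)\big)\prod_{i=1}^{j_0}b_i(t)\ll Ty^{-100}.
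\]
\end{lemma}

\begin{proof}
Write $\beta_0(t)$ for the sum over $p$. Introduce $r_0$ variables $h_l\in[T^{1/2}]$, indexed by the pairs $l=(S,\iota)$ with $S\subset[j_0]$, $|S|=s$ and $\iota\in[s+1]$. Put $d_l=\prod_{i\in S}\ell_i\le T^{1/4}$. Replace $t$ by $t+\sum_ld_lh_l$ and average over $h$. The error is $O(T^{3/4}P)$.

Fix $t$. The shifted values of $m_i$ and $b_i$ do not depend on $h_{(S,\iota)}$ when $i\in S$. Expanding the product, the argument of $\psi_1$ becomes a sum of $j_0(r_0+1)=J$ terms. Each term is a shifted $m_i$, multiplied either by a constant or by a constant times one $h_l$.

Consider any $s$ of these terms. The indices $i$ occurring in them lie in some set $S$ of size $s$. At most $s$ of the variables $h_{(S,1)},\dots,h_{(S,s+1)}$ occur as multipliers. So there is a variable on which none of these terms depends. By the definition of $\cA(s,J)$, the factor $\psi_1$ is thus a cylinder function of $h$. The same holds for $\psi_2$ and for each $b_i$.

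Since $P^{2^{-r_0}}=y^{100}$, it suffices by \eqref{box} to show that
\[
\Big\|\beta_0\Big(t+\sum_ld_lh_l\Big)\Big\|_\Box^{2^{r_0}}\ll\frac1P.
\]
Expand the left side as a sum over tuples of primes $(p_\omega)$. For each tuple, replace the average over $h^0,h^1$ by a complete average modulo $\prod_\omega p_\omega$. The total error is $O(P^{2^{r_0+1}}T^{-1/2})=O(1/P)$.

The complete average factors over the distinct primes in the tuple. It vanishes if some prime occurs exactly once. Suppose that $p$ occurs at least twice. Since $p\nmid d_l$, the linear forms at two different vertices are independent and uniform modulo $p$. As $|\xi_p|\le1$ and $|\xi_p|$ has mean at most $2/p$, the factor at $p$ is $O(p^{-2})$. Finally $\sum_{p\in\cP}p^{-2}\ll1/P$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fluct} for $N\ge x^{1/2+3\rho}$]
Fix $q\in\cQ$, a reduced class $a$, a function $\psi\in\cA(s,J)$, and $m$ coprime to $q$. The $n\in I$ with $mn\equiv a\Mod q$ form a progression $n_0+q[T]$ with $T\ll N/q$. Moreover $\xi_p(n_0+qt)=\xi_p(t-c_p)$ for suitable $c_p$.

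If $T\ge x^\rho$, apply Lemma \ref{twist} with all $\ell_i=1$, $m(t)=m$ and $\psi_2=1$. Otherwise use the trivial bound. In either case $\sum_n\beta(n)\psi(mn)\ll y^{-100}N/q$. Summing over $m$ and $q$ gives $\cE(\alpha*\beta)\ll x/y$.
\end{proof}

\section{Type II estimates}\label{typeII}

\subsection{Almost balanced sums}

We first show that the classes $a_q\overline n\Mod q$ with $n\le N$ form a pseudorandom family, for any choice of the $a_q$.

\begin{lemma}\label{sample}
Let $r=2^k$. There is $c>0$, depending on $k$ but not on $\rho$, with the following property. Let $N\le Q\le M$, with $N$ a positive integer, and let $(a_q,q)=1$. Put
\[
\nu(q,m)=\#\{n\in[N]:mn\equiv a_q\Mod q\}-\frac Nq1_{(m,q)=1}
\]
for $q\in\cQ$, and $\nu(q,m)=0$ for other $q$. If $\alpha_1,\dots,\alpha_r$ are $1$-bounded and supported on $[M]$, and $t_1,\dots,t_r$ are integers of size $O(M/Q)$, then
\[
\sum_{q,m\in\Z}\nu(q,m)\prod_{i=1}^r\alpha_i(m+qt_i)\ll QMx^{-c}.
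\]
\end{lemma}

\begin{proof}
We may assume that $y\le x^{1/100}$. Let $Z=x^{2^{-r}/20}$. Replace $(q,m)$ by
\[
\Big(q+\sum_iz_i,\ m-\sum_iz_it_i\Big)
\]
and average over $z\in[Z]^r$. The factor $\alpha_i$ then does not depend on $z_i$, and only $q\asymp Q$, $|m|\le CM$ contribute. By \eqref{box} and H\"older's inequality, it suffices to save a power of $x$ in
\begin{equation}\label{nusum}
\sum_{|m|\le CM}\ \prod_{\omega\in\{0,1\}^r}\nu(q_\omega,m-v_\omega),\qquad q_\omega=q+\sum_iz_i^{\omega_i},\quad v_\omega=\sum_iz_i^{\omega_i}t_i,
\end{equation}
on average over $q,z^0,z^1$.

We have $|\nu|\le1$. Discarding a proportion $O(1/Z)$ of the pairs $(z^0,z^1)$, we may assume that $q_\omega\ne q_0$ for all $\omega\ne0$. Then $(q_0,q_\omega)\le rZ$, so
\[
\prod_{\omega\ne0}(q_0,q_\omega)\ll x^{1/20}.
\]
We may also assume that every $q_\omega$ lies in $\cQ$. Fourier expansion of $1_{[N]}$ modulo $q$ gives
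\[
\nu(q,m)=1_{(m,q)=1}\sum_{0<|\lambda|\le q/2}c_{q,\lambda}\,e(\lambda a_q\overline m/q),\qquad c_{q,\lambda}\ll1/|\lambda|.
\]
Insert this in each factor of \eqref{nusum}. The coefficients have total mass $\LL^{O(1)}$, and those with $(\lambda_0,q_0)>x^{1/10}$ have mass at most $x^{-1/10+o(1)}$.

Fix one of the other terms. Consider the primes which divide $q_0$ exactly once, and divide neither $\lambda_0$ nor any other $q_\omega$. Their product exceeds $x^{1/4}$, and each is at most $y$. So some of them have product $d\in[x^{1/10},x^{1/9}]$.

Each of $q_0/d$ and the $q_\omega$ with $\omega\ne0$ is a product of three pairwise coprime integers not exceeding $x^{1/5}$. By the Chinese remainder theorem, the summand therefore has the form
\[
\Phi(m-v_0)\prod_{i=1}^jb_i(m),\qquad\Phi(m)=1_{(m,d)=1}e(\lambda'\overline m/d).
\]
Here $j=3\cdot2^r$ and $(\lambda',d)=1$, and $b_i$ is $1$-bounded with a period $\ell_i\le x^{1/5}$ coprime to $d$. Replace $m$ by $m+\sum_i\ell_ih_i$ and average over $h\in[d]^j$. By \eqref{box}, the sum over $m$ is
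\[
\ll M\|\Phi\|_{U^j(\Z/d\Z)}+x^{1/3}.
\]

The norm factors over the primes $p\mid d$, and we bound each factor as in \cite{FKM}. For all but a proportion $O_j(1/p)$ of $h\in\mathbb F_p^j$, the rational function $\sum_\omega(-1)^{|\omega|}(m+\omega\cdot h)^{-1}$ has a simple pole at $m=0$. By Weil's bound, the $2^j$th power of the factor at $p$ is $O_j(p^{-1/2})$. Hence $\|\Phi\|_{U^j(\Z/d\Z)}^{2^j}\le d^{-1/2+o(1)}$. Since $M\ge x^{1/2}$, this gives the required saving.
\end{proof}

\begin{proposition}\label{balanced}
Let $MN\asymp x$ and $x^{1/2}y^2\le M\le x^{1/2+4\rho}$. Let $\alpha$ and $\beta$ be divisor-bounded and supported on $[M]$ and $[N]$ respectively. Then, with $\cU$ as in \eqref{defU},
\[
\cE(\alpha*\beta)\ll x\LL^{O(1)}\cU(\alpha)+x^{1-\rho}.
\]
\end{proposition}

\begin{proof}
We may take $N$ to be an integer, and we have $N\le Q$. Choose any reduced $a_q$ and any $\psi_q\in\cA(s,J)$. For fixed $q,n$, consider
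\[
\sum_{m:\ mn\equiv a_q\Mod q}\alpha(m)\psi_q(mn).
\]
Replace $m$ by $m+q(h_1+\dots+h_k)$ and average over $h\in[H]^k$. Since $k=s+1$, the factor $\psi_q$ becomes a cylinder function of $h$. By \eqref{box}, the quantity to be estimated is at most
\[
\sum_{q\in\cQ}\sum_{n\in[N]}|\beta(n)|\sum_{\substack{|m|\ll M\\mn\equiv a_q\Mod q}}\Box_\alpha(q,m)^{2^{-k}}.
\]
By H\"older's inequality, this is $\ll x^{1-2^{-k}}\LL^{O(1)}\Sigma^{2^{-k}}$, where
\[
\Sigma=\sum_{q\in\cQ}\sum_m\Big(\frac Nq1_{(m,q)=1}+\nu(q,m)\Big)\Box_\alpha(q,m).
\]
Since $\Box_\alpha\ge0$, the first term contributes at most $MN\,\cU(\alpha)^{2^k}$. For the second, expand $\Box_\alpha$, fix $h^0,h^1$, and apply Lemma \ref{sample} with $t_\omega=\sum_ih_i^{\omega_i}$. This gives a bound $QMx^{-c+o(1)}\le x^{1+5\rho-c+o(1)}$, which suffices because $\rho$ is small in terms of $k$.
\end{proof}

\begin{corollary}\label{mobius}
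Let $MN\asymp x$ and $x^{1/2+\rho}\le M\le x^{1/2+4\rho}$. Let $x^{\rho^2}\le N_0\le M$, and let $I\subset[N_0]$ be an interval. If $\gamma$ and $\beta$ are divisor-bounded and supported on $[M/N_0]$ and $[N]$ respectively, then $(\mu1_I)*\gamma*\beta$ is negligible.
\end{corollary}

\begin{proof}
Put $\alpha=(\mu1_I)*\gamma$, and let $r$ be given by Lemma \ref{concat} with $\varepsilon=\rho/2$. Local functions are preserved by dilation. So Theorem \ref{leng}, Lemma \ref{dual}(i) and \eqref{cutoff} give, for every $A'$,
\[
\|\alpha\|_{r-1,r}\le\|\mu1_I\|_{r-1,r}\sum_n|\gamma(n)|\ll_{A'}M\LL^{-A'}.
\]
Let $j$ be large in terms of $k$ and $\rho$, and let $A$ be large in terms of $j$. Write $\alpha=\alpha_0+\alpha_1$, where $\alpha_1=\alpha1_{|\alpha|>\LL^A}$. Then
\[
\sum|\alpha_1|\le\sum|\alpha_1|^{2^k}\le\LL^{-2jA}\sum|\alpha|^{2^k+2j}\ll M\LL^{-jA}.
\]
Hence $\cU(\alpha_1)\ll\LL^{-A}$ and $\|\alpha_0\|_{r-1,r}\ll M\LL^{-jA}$.

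Apply Lemmas \ref{dual}(ii) and \ref{concat} to the $1$-bounded function $\LL^{-A}\alpha_0$. Since $j$ is large, they give $\cU(\LL^{-A}\alpha_0)\ll\LL^{-2A}$. Thus $\cU(\alpha)\ll\LL^{-A}$, and Proposition \ref{balanced} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fluct} for $x^{1/2}y^2\le N\le x^{1/2+3\rho}$]
Apply Proposition \ref{balanced} with the two sequences interchanged, so that $H=\lfloor N/Q\rfloor\gg y$. It suffices to show that $\cU(\beta)^{2^k}\ll1/y$. We have
\[
\cU(\beta)^{2^k}=\E_{h^0,h^1}\frac1{QN}\sum_{Q\le q\le2Q}\sum_m\prod_\omega\cC^{|\omega|}\beta(m+qt_\omega),\qquad t_\omega=\sum_ih_i^{\omega_i}.
\]
The choices of $h^0,h^1$ for which two of the $t_\omega$ coincide contribute $O(1/H)$. Fix any other choice, and expand over tuples of primes $(p_\omega)$. The pair $(q,m)$ ranges over a convex region of dimensions $O(Q)\times O(N)$. We may replace the sum by the area of the region times the complete average modulo $\prod_\omega p_\omega$. After normalization, the total error is $O(P^{2^{k+1}}/Q)$.

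As in Lemma \ref{twist}, the complete average vanishes if some prime occurs exactly once. A repeated prime $p$ gives a factor $O(p^{-2})$, unless $p$ divides some $t_\omega-t_{\omega'}$ with $\omega\ne\omega'$. There are $O(1)$ such exceptional primes, and each gives a factor $O(1/p)$. The total is therefore $O(1/P)$.
\end{proof}

\subsection{Unbalanced sums}

In the remaining range we apply the Cauchy--Schwarz inequality with a divisor of the modulus kept outside, as in \cite{BFI,Zhang,ST}. For arbitrary classes $a_q$ this links the two short variables by a lattice condition, which also appears in \cite{May}. We apply Lemma \ref{twist} along a short vector of the lattice.

\begin{proof}[Proof of Proposition \ref{fluct} for $x^{\rho^2}\le N\le x^{1/2}y^2$]
Choose reduced $a_q$ and $\psi_q\in\cA(s,J)$. Constants of modulus $1$ can be absorbed into $\psi_q$, so it suffices to show that
\[
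S=\sum_{q\in\cQ}\ \sum_{mn\equiv a_q\Mod q}\alpha(m)\beta(n)\psi_q(mn)\ll x/y.
\]
Let $U=Ny^{-20}$. By smoothness, each $q\in\cQ$ has a divisor $u(q)\in[U/y,U]$. Apply the Cauchy--Schwarz inequality in $m$ and in the value of $u(q)$. This gives $|S|^2\le x^{o(1)}UM\Sigma$, where
\begin{gather*}
\Sigma=\sum_{\substack{q_1,q_2\in\cQ\\u(q_1)=u(q_2)}}\ \sum_{n_1,n_2\in I}\beta(n_1)\overline{\beta(n_2)}\,G(n_1,n_2),\\
G(n_1,n_2)=\sum_{\substack{m\in[M]\\mn_i\equiv a_{q_i}\Mod{q_i},\ i=1,2}}\psi_{q_1}(mn_1)\overline{\psi_{q_2}(mn_2)}.
\end{gather*}
Since $UM\asymp xy^{-20}$, it is enough to prove that
\begin{equation}\label{goal}
\Sigma\ll xy^{16}.
\end{equation}

\subsubsection*{The lattice}
Let $g=(q_1,q_2)\ge U/y$ and $\ell=q_1q_2/g$. The function $G$ vanishes outside the lattice
\[
\Gamma=\{(n_1,n_2)\in\Z^2:a_{q_2}n_1\equiv a_{q_1}n_2\Mod g\},
\]
which has index $g$. Also $|G|\le1+M/\ell\ll1+g/N$, and $|\Gamma\cap I^2|\le N(1+N/g)$. There are $O(Q^2/g^2)$ pairs of moduli with a given $g$. So the pairs with $g>N$ contribute $O(Q^2\LL)$ to $\Sigma$, which is acceptable.

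The number of remaining pairs is
\begin{equation}\label{pairs}
\ll Q^2y/U\ll xy^{23}/N.
\end{equation}
For each of them we have $\ell\gg M$ and $G\ll1$. Moreover, either coordinate of a point of $\Gamma\cap I^2$ determines the other up to $O(y^{21})$ choices. By \eqref{pairs}, an error $O(Ny^{-7})$ for each pair is acceptable.

Let $\mathbf e=(e_1,e_2)$ be a shortest nonzero vector of $\Gamma$ in the maximum norm. By Minkowski's theorem, $\|\mathbf e\|\le g^{1/2}\le N^{1/2}$. Neither coordinate vanishes, since the other would then be divisible by $g$.

\subsubsection*{The line through the origin}
We remove the points of $\Z\mathbf e$. If $\|\mathbf e\|>y^{10}$, at most $Ny^{-10}$ of them lie in $I^2$.

If $\|\mathbf e\|\le y^{10}$, then at these points $n_1/n_2$ has numerator and denominator at most $y^{10}$ in lowest terms. This is a symmetric relation, and each $n_1$ is related to at most $y^{10}\tau(n_1)$ values of $n_2$. Put $R(v)=\#\{q\in\cQ:v\equiv a_q\Mod q\}$. The total contribution of related pairs, over all $q_1,q_2$, is
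\[
\ll\sum_{m\in[M]}\ \sum_{\substack{n_1,n_2\in I\\\text{related}}}R(mn_1)R(mn_2)\le x^{o(1)}y^{10}\sum_{v\le MN}R(v)^2.
\]
The last sum is at most $\sum_{q_1,q_2}(MN/[q_1,q_2]+1)\ll x\LL+Q^2$. So this contribution is at most $x^{1+o(1)}y^{12}$, which is acceptable.

\subsubsection*{Reduction to segments}
Fix $q_1,q_2$. Delete from both copies of $\beta$ the $O(1)$ primes dividing $e_1e_2$. This costs $O(Ny^{21}/P)$.

Let $T=\lfloor N^{1/4}\rfloor$. On each line parallel to $\mathbf e$ and not through the origin, cut the points of $\Gamma\cap I^2$ into segments
\[
\{(n_1+te_1,n_2+te_2):t\in[T]\}.
\]
The points left over lie within $N^{3/4}$ of the boundary of $I^2$, so there are $O(N^{3/4}y^{21})$ of them. There are $O(Ny^{21}/T)$ segments. It therefore suffices to show that each segment contributes $O(Ty^{-28})$.

Write $G(t)$ for the value of $G$ at the $t$th point of a segment. Since $p\nmid e_1e_2$, the contribution has the form
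\begin{equation}\label{segment}
\sum_{p,p'}\gamma_p\overline{\gamma_{p'}}\sum_{t\in[T]}\xi_p(t-c_p)\xi_{p'}(t-c'_{p'})G(t).
\end{equation}
We have $c_p\equiv c'_p\Mod p$ only if $p$ divides the nonzero integer $n_1e_2-n_2e_1$. This happens for $O(1)$ primes. Hence the terms with $p=p'$ contribute
\[
\ll T\sum_{p\in\cP}p^{-2}+T/P\ll T/P.
\]

\subsubsection*{The structure of $G$}
We have $\ell\le x^2$, and every prime power dividing $\ell$ is at most $y$. Grouping prime powers greedily, we write $\ell=\ell_1\cdots\ell_{j_0}$ with pairwise coprime $\ell_i\le x^{\rho^2/(20s)}$. Some factors may equal $1$.

For each $i$, consider the two congruences
\[
m(n_\iota+te_\iota)\equiv a_{q_\iota}\Mod{(q_\iota,\ell_i)},\qquad\iota=1,2.
\]
They have at most one common solution modulo $\ell_i$, because the classes $a_{q_\iota}$ are reduced. If a solution exists, put $b_i(t)=1$, and let $m_i(t)\in[0,\ell)$ be congruent to it modulo $\ell_i$ and to $0$ modulo $\ell/\ell_i$. Otherwise put $b_i(t)=m_i(t)=0$. Both functions have period $\ell_i$.

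With $m^{(v)}(t)=v\ell+\sum_im_i(t)$, we have
\[
G(t)=\prod_ib_i(t)\sum_{v\in\Z}1_{[M]}\big(m^{(v)}(t)\big)\,\psi_{q_1}\big((n_1+te_1)m^{(v)}(t)\big)\,\overline{\psi_{q_2}\big((n_2+te_2)m^{(v)}(t)\big)}.
\]
Only $O(1)$ values of $v$ contribute, since $M\ll\ell$. Absorb $v\ell$ into $m_1$. Expand $1_{[M]}$ by \eqref{cutoff}, and absorb each factor $e(\theta m_i(t))$ into $b_i(t)$. This writes $G$ as a combination, of total mass $O(\LL)$, of weights of the form allowed in Lemma \ref{twist}.

\subsubsection*{Conclusion}
In the terms of \eqref{segment} with $p\ne p'$, fix $p'$ and the class $c$ of $t$ modulo $p'$. Parametrizing this class preserves the form of the weights and of the sum over $p\ne p'$. It leaves a sum of length $\asymp T/p'$, which exceeds $x^{\rho^2/5}$. By Lemma \ref{twist}, these terms contribute
\[
\ll\sum_{p'\in\cP}\ \sum_{c\Mod{p'}}|\xi_{p'}(c-c'_{p'})|\,\frac T{p'}\,\LL y^{-100}\ll T\LL y^{-100}.
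\]
This proves \eqref{goal}. Proposition \ref{fluct} is now established in all three ranges.
\end{proof}

\section{Combining the estimates}\label{combine}

It remains to prove Proposition \ref{approx}. A \emph{block} is a function
\[
F(n)=\sum_{n_1\cdots n_j=n}\gamma_1(n_1)\cdots\gamma_j(n_j)\,V\Big(\frac{n_1}{N_1},\dots,\frac{n_j}{N_j}\Big),
\]
where $j\ll1$, $|\gamma_i|\le1$, $N_i\ge1$ and $N_1\cdots N_j\ll x$. The weight $V$ is smooth and supported in a fixed compact subset of $(0,\infty)^j$, and each of its derivatives is $O(1)$. We call $N_i$ the \emph{size} of the variable $n_i$. The variable is \emph{free} if $\gamma_i=1$ identically, and \emph{long} if $N_i>x^{\rho^2}$.

Variables are separated in the usual way. Mellin inversion writes $V$ as an integral of products $\prod_l(n_l/N_l)^{it_l}$ against a rapidly decreasing function of $t$, and we retain the restrictions $n_l\asymp N_l$. Partial summation then writes any one factor $n_l^{it_l}1_{n_l\asymp N_l}$ as a combination of indicators of intervals, of total mass $O(1+|t_l|)$.

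\begin{lemma}[Splitting and merging]\label{moves}
Let $F$ be a block with a long free variable of size $N_1$. Call a variable \emph{prime} if it has size $P$ and coefficient $1_\cP$.
\begin{enumerate}
\item[(i)] Up to a negligible function, $F$ is $O(\LL)$ times a block in which that free variable is replaced by a prime variable and a free variable of size $N_1/P$.
\item[(ii)] Suppose that $F$ also has a prime variable. Up to a negligible function, $F$ is a block in which these two variables are replaced by one free variable of size $N_1P$.
\end{enumerate}
In both cases the other variables keep their sizes and coefficients.
\end{lemma}

\begin{proof}
Let $N>x^{\rho^2}$ and $NN_2\cdots N_j\ll x$. By separation of variables and Proposition \ref{fluct}, every function of the form
\begin{equation}\label{difference}
v\mapsto\sum_{nn_2\cdots n_j=v}\ \sum_{p\in\cP}\xi_p(n)\gamma_2(n_2)\cdots\gamma_j(n_j)\,V\Big(\frac nN,\frac pP,\frac{n_2}{N_2},\dots,\frac{n_j}{N_j}\Big)
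\end{equation}
is negligible.

For (i), let $\sigma=\sum_{p\in\cP}1/p\asymp1/\LL$. Let $F'$ be obtained from $F$ by inserting the factor $\sum_{p\in\cP}1_{p\mid n_1}$. Writing $n_1=pn_1'$ shows that $F'$ is a block of the required kind, and $F'-\sigma F$ has the form \eqref{difference}.

For (ii), let $p$ be the prime variable and put $n=pn_1$. The weight attached to $n$ is
\[
\sum_{p\in\cP}1_{p\mid n}\,V\Big(\frac n{N_1P}\cdot\frac Pp,\ \frac pP,\ \dots\Big).
\]
Replacing $1_{p\mid n}$ by $1/p$ changes $F$ by a function of the form \eqref{difference}. Since $\sigma\le1$, what remains is an admissible smooth weight in $n/(N_1P)$ and the other variables.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $K=\lceil1/\rho\rceil$ and $\mu_0=\mu1_{[x^{1/K}]}$. On $[x]$, Heath-Brown's identity \cite[Section 13.3]{IK} gives
\[
\mu=\sum_{j=1}^K(-1)^{j-1}\binom Kj\mu_0^{*j}*1^{*(j-1)},\qquad\Lambda=\mu*\log.
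\]
Apply a smooth dyadic partition of unity to each variable, and absorb $(\log n)/\LL$ into the smooth weight. On $[x]$, this writes $f$ as a linear combination of blocks with coefficients of total size $\LL^{O(1)}$. Each block has at most $2K$ variables. Each variable is either free, or a \emph{M\"obius variable} with coefficient $\mu_0$ and size $O(x^\rho)$.

By \eqref{cutoff}, multiplying by $1_{[x]}$ preserves negligibility. So it suffices to show that each block is a short divisor sum plus a negligible function. A block with $N_1\cdots N_j\le x^{1-\rho}$ is negligible by the trivial bound. There are two other cases.

\subsubsection*{Some M\"obius variable is long}
Apply Lemma \ref{moves}(i) until no free variable is long. This takes $O(1)$ steps, and afterwards every variable has size $O(x^\rho)$. Starting with the long M\"obius variable, collect variables until the product of their sizes first reaches $x^{1/2+\rho}$. That product is then $O(x^{1/2+2\rho})$.

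Separate the variables, applying partial summation to the long M\"obius variable. Each resulting convolution has the form treated in Corollary \ref{mobius}. Hence the block is negligible.

\subsubsection*{No M\"obius variable is long}
Since $2K\rho^2\le3\rho$, there is a long free variable, say $n_1$. Suppose that another free variable is long. Split a prime variable from it by Lemma \ref{moves}(i), and merge that prime into $n_1$ by Lemma \ref{moves}(ii). This multiplies $N_1$ by $P$, divides the other size by $P$, and leaves the number of variables unchanged.

After $O(1)$ such steps, $n_1$ is the only long variable. The product $d$ of the others is then $O(x^{3\rho})$, so $d\le D$. The block now equals $\sum_{d\mid n}\lambda_d(n)$, with
\[
\lambda_d(u)=\sum_{n_2\cdots n_j=d}\gamma_2(n_2)\cdots\gamma_j(n_j)\,V\Big(\frac u{dN_1},\frac{n_2}{N_2},\dots,\frac{n_j}{N_j}\Big).
\]
This is a short divisor sum, and remains one after multiplication by the factor $\LL^{O(1)}$ accumulated along the way. The construction does not depend on $Q$ or $A$.
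\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{nil}.

\section{Linear equations in primes to large moduli}

\begin{proof}[Proof of Theorem \ref{linear}]
Put $k=t-1$, $N=x/q$ and $w=\exp(\sqrt\LL)$. Let $A_1$ be large in terms of $A$ and $t$, and let $\eta=\LL^{-A_1}$. Let $\mathcal B$ consist of the $q\in\cS(x,\delta_k)$ such that
\[
\|\Lambda-\Lambda_{q,w}\|_{U^k(x;q,a)}>\eta^{k+1}
\]
for some reduced $a$. By Theorem \ref{main}, we have $\sum_{q\in\mathcal B}1/q\ll\LL^{-A}$.

Let $q\notin\mathcal B$. We replace $\Lambda$ by $\Lambda_{q,w}$ in one factor at a time, by the generalized von Neumann argument of \cite{GT}. Restrict both functions to $[x]$, where they are $O(\LL)$, and consider the first factor. For $i\ge2$, choose $\mathbf v_i\in\Z^d$ with $L_i(\mathbf v_i)=0$ and $L_1(\mathbf v_i)\ne0$. Replace $\mathbf n$ by $\mathbf n+\sum_{i\ge2}h_i\mathbf v_i$ and average over $h_i\in[\eta N]$. By convexity, the error is $O(\eta N^d\LL^t)$.

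The $i$th factor does not depend on $h_i$. By \eqref{boxU}, the replacement in the first factor therefore costs
\[
\ll N^d\LL^t\big(\eta+\eta^{-k}\|\Lambda-\Lambda_{q,w}\|_{U^k(x;q,b_1)}\big)\ll N^d\LL^{-A}.
\]
The other factors are treated in the same way.

It remains to evaluate
\[
\Big(\frac{qW}{\varphi(qW)}\Big)^t\#\Big\{\mathbf n\in\Omega\cap\Z^d:\Big(\prod_i(qL_i(\mathbf n)+b_i),W\Big)=1\Big\}.
\]
If some $\beta_p$ vanishes, then $p\ll1$, and both this count and the claimed main term are zero. Otherwise this is a sieve problem of dimension $t$, with remainder $O(l^dN^{d-1})$ for a squarefree modulus $l$. The fundamental lemma, at level $N^{1/(2d+2)}$, evaluates it as
\[
\operatorname{vol}(\Omega)\prod_{p\mid qW}\beta_p+O(N^d\LL^{-A}).
\]
For $p\nmid qW$ the forms are pairwise independent modulo $p$, so $\beta_p=1+O(p^{-2})$. The omitted factors thus have product $1+O(1/w)$, and the theorem follows.
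\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
Take $1\le a_1,a_2\le q$. Apply Theorem \ref{linear} to the forms $n_1$, $n_2$, $-n_1-n_2$, with $(b_1,b_2,b_3)=(a_1,a_2,x-a_1-a_2)$. The admissible triangle has area $\gg(x/q)^2$. Since $x$ is odd, we have $\prod_p\beta_p\gg1$.

It remains to discard proper prime powers. A reduced class modulo $q$ contains at most $x^{o(1)}(1+\sqrt x/q)$ squares up to $x$, and there are $O(x^{1/3})$ higher powers in all. So the solutions involving a proper prime power contribute $o((x/q)^2)$.
\end{proof}

\end{document}
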